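\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Que}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\R}{\mathbb R}
\newcommand{\tM}{\tilde M}

\begin{document}

\title{Coarse and isometric rigidity of horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed negatively curved manifold of dimension $n+1\geq 3$ has constant curvature as soon as one horosphere in its universal cover is quasi-isometric to $\R^n$, or merely has uniform volume growth of exponent at most $n$. The manifold is locally symmetric as soon as one horosphere is quasi-isometric to a homogeneous space or carries a non-zero Killing field. If it is not locally symmetric, the induced metric of one horosphere determines its marked length spectrum up to finite covers and scale. No pinching is assumed.
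\end{abstract}

\maketitle

\section{Introduction}

By Mostow's theorem, a closed hyperbolic manifold of dimension at least three can be recovered from its fundamental group. In variable negative curvature more data are needed, and Besson, Courtois and Hersonsky proposed to look for them in the horospheres.

\begin{Que}[cf.\ \cite{BCH1}, Question 1.1]\label{question}
Can a closed negatively curved manifold of dimension at least three be recovered from the geometry of its horospheres?
\end{Que}

The known answers involving the induced metric concern real hyperbolic manifolds. The main theorem of \cite{BCH1} says that a strongly $1/4$-pinched or relatively $1/2$-pinched manifold has constant curvature if the stable holonomy and the parallel transport agree on one horosphere. This hypothesis forces the horosphere to be flat. In \cite{BCH2} the same authors integrate the Riccati and Gauss equations and show, without pinching, that one flat horosphere is enough, and even one horosphere of non-negative scalar curvature. These are conditions on the curvature of the horosphere. Its large scale geometry was studied by Courtois, Lessa and Sequeira \cite{CLS}, who compute the volume growth of horospheres in diagonal Heintze groups and raise the problem of understanding it for closed manifolds. In this paper we replace flatness by a condition on volume growth, we characterize all the locally symmetric manifolds, and we address Question \ref{question} for two arbitrary manifolds.

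\smallskip

Let us fix the notation. Throughout, $M$ is a closed connected smooth Riemannian manifold of negative sectional curvature and of dimension $n+1$, with $n\geq 2$. We write $\tM$ for its universal cover, $\partial\tM$ for the boundary at infinity, $\Gamma$ for the fundamental group and $h$ for the volume entropy. A horosphere $H\subset\tM$ is diffeomorphic to $\R^n$. We always endow it with the induced Riemannian metric, whose distance and open balls are denoted by $d_H$ and $B_H(x,r)$. Its growth function is
$$V_H(r)=\sup_{x\in H}\vol B_H(x,r).$$

\begin{Thm}[Main Theorem]\label{main}
Let $H$ be any horosphere in $\tM$.
\begin{enumerate}
\item Either $M$ has constant curvature, or there exists $\varepsilon>0$ such that $V_H(r)\geq r^{n+\varepsilon}$ for all large $r$. In particular, if $H$ is quasi-isometric to $\R^n$, then $M$ is homothetic to a real hyperbolic manifold.
\item $M$ is locally symmetric if and only if $H$ is quasi-isometric to a proper geodesic space with cocompact isometry group.
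\end{enumerate}
\end{Thm}

Part (1) contains the main theorem of \cite{BCH1} and the flat case of \cite{BCH2}. The number $\varepsilon$ has to depend on $M$: if $-\kappa^2\leq K\leq -1$, then $V_H(r)\leq Cr^{n\kappa}$ for $r\geq1$. Part (2) applies, for example, when $H$ is quasi-isometric to a connected Lie group or to a finitely generated group. The next result shows that one continuous symmetry of $H$ is already enough.

\begin{Thm}\label{killing}
If one horosphere in $\tM$ carries a non-zero Killing field, then $M$ is locally symmetric.
\end{Thm}

We then come to two arbitrary manifolds $M_1$, $M_2$ of the above kind. Let $\ell_i(\gamma)$ be the translation length of $\gamma\in\Gamma_i=\pi_1(M_i)$ in $\tM_i$.

\begin{Thm}\label{two}
Let $f:H_1\to H_2$ be an isometry from a horosphere in $\tM_1$ onto a horosphere in $\tM_2$.
\begin{enumerate}
\item Either $\tM_1$ and $\tM_2$ are homothetic symmetric spaces, or there are finite index subgroups $\Gamma_i'\subset\Gamma_i$, an isomorphism $\iota:\Gamma_1'\to\Gamma_2'$ and $\lambda>0$ such that $\ell_2\circ\iota=\lambda\,\ell_1$.
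\item If $f$ also preserves the second fundamental form, then $f$ extends to an isometry $\tM_1\to\tM_2$.
\end{enumerate}
\end{Thm}

Thus one horosphere with its two fundamental forms determines $\tM$. With the induced metric alone we fall short of this conclusion: we obtain the marked length spectrum of a finite cover, up to scale. That $\tM_1$ and $\tM_2$ are then homothetic would follow from the Burns--Katok conjecture \cite{BuK}, which is open in these dimensions. We also do not know whether the supremum in the definition of $V_H$ can be replaced by a fixed centre in Theorem \ref{main}.

Both standing assumptions are needed. In dimension two every horosphere is a line. The Heintze metrics $dt^2+\sum e^{-2a_it}dy_i^2$, $a_i>0$, are negatively curved and have flat horospheres $\{t=\mathrm{const}\}$, but they are symmetric only when the $a_i$ coincide.

\smallskip

Besides $d_H$, a horosphere carries the Hamenst\"adt distance $\rho_H$, which the geodesic flow multiplies by a constant factor (see Section \ref{geometry}). The proof of Theorem \ref{main} ends with the following statement. It is a combination of known theorems, recalled in the Appendix.

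\begin{Thm}\label{boundary}
Assume that $K\leq-1$ and that, for some horosphere $H$ and some $\beta>0$, the function $\rho_H^\beta$ is bi-Lipschitz equivalent to a distance $d$. If $\beta=h/n$, then $M$ has constant curvature. If $(H,d)$ is a Carnot group with a Carnot--Carath\'eodory distance, then $M$ is locally symmetric.
\end{Thm}

Two related results should be mentioned. Kinneberg \cite{Ki} proves an entropy rigidity theorem under an asymptotic upper curvature bound, which in our setting amounts to $d_H\geq c\rho_H^{h/n}$ at large distances. Groves, Stark, Walsh and Whyte \cite{GSWW} prove that a finitely generated group quasi-isometric to a space with a warped product horoball over an infinite finitely generated group is virtually a rank one lattice. In both works the rate at which the flow contracts horospheres is part of the hypothesis. Our hypotheses do not mention the flow, and the main difficulty is to relate $d_H$ to $\rho_H$.

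\smallskip

Let us describe how this is done. Call a point thick at a given scale if its $d_H$-ball is comparable to a $\rho_H$-ball. The flat horospheres of a non-symmetric Heintze metric have no thick points at large scales. Using the action of $\Gamma$, we show that for a closed manifold thick points occur everywhere and at all scales. When $H$ is coarsely homogeneous, this gives $d_H\asymp\rho_H^\beta$ at large distances. For volume growth we use a weighted form of Papasoglu's method of minimal separating sets \cite{Pa}. It shows that if the balls around thick points have little volume, then some other balls have too much. Theorem \ref{killing} comes from the argument for thick points, applied to the space of orbits of the isometry group of $H$. For Theorem \ref{two}, a drift argument in the spirit of Ratner \cite{Ra} extends $f$ to a homeomorphism between the unit tangent bundles which preserves the strong stable foliations. That such a homeomorphism determines the periods up to scale goes back to Marcus \cite{Ma} for surfaces; see Gogolev \cite{Go} for higher dimensions. We include the short argument needed here.

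\smallskip

Section \ref{geometry} collects the facts on horospheres that we use, and Section \ref{thick} constructs thick points. Theorems \ref{main}, \ref{killing} and \ref{two} are proved in Sections \ref{growth}, \ref{fields} and \ref{isometry}, respectively. The Appendix contains the proof of Theorem \ref{boundary}.

\section{Geometry of horospheres and the Hamenst\"adt distances}\label{geometry}

In this section we recall the two distances on a horosphere and introduce three functions which compare them. We normalize the metric so that $-\kappa^2\leq K\leq-1$. The letters $c,C$ denote positive constants, depending only on $M$ unless the context indicates otherwise, and $\asymp$ means equality up to such factors.

\subsection{Geometry of horospheres}
We identify a pointed horosphere $(H,x)$ with the unit normal vector at $x$ pointing to the centre of $H$. The space of pointed horospheres is then $T^1\tM$, which is compact modulo $\Gamma$, and horospheres are the strong stable leaves. If $(H_j,x_j)\to(H,x)$, then $H_j$ converges to $H$ smoothly on compact sets, and horospheres have uniformly bounded geometry \cite[Proposition 2.1]{BCH1}.

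Every strong stable leaf is dense in $T^1M$ \cite{An}. We refer to this as \emph{minimality}. By compactness, for each $\varepsilon>0$ all leafwise balls of a large enough radius are $\varepsilon$-dense. Minimality implies that a $\Gamma$-invariant upper semicontinuous function of $(H,x)$ which does not depend on $x$ is constant. It also implies that $V_H$ does not depend on $H$, so we write $V$ for it.

Let $\xi$ be the centre of $H$. For $t\in\R$, let $H^t$ be the horosphere obtained by pushing $H$ a distance $t$ towards $\xi$. \emph{We identify $H$, and each $H^t$, with $\partial\tM\setminus\{\xi\}$ by means of the geodesics issuing from $\xi$.} So a point or a path of $\partial\tM$ may be viewed in any horosphere whose centre it avoids. By \cite{HI},
\begin{equation}\label{contraction}
e^{-\kappa t}d_H\leq d_{H^t}\leq e^{-t}d_H\qquad(t\geq0),
\end{equation}
and two points of $H$ at distance $d$ in $\tM$ are at distance at most $\frac2\kappa\sinh\frac{\kappa d}2$ in $H$.

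\subsection{Hamenst\"adt distances}
We refer to \cite{Ha1,Bo,HP} for the following. Fix $o\in\tM$ and let $\rho_o(x,y)=e^{-(x|y)_o}$ be the visual distance on $\partial\tM$. Let $b_H$ be the Busemann function which vanishes on $H$ and decreases towards $\xi$. The formula
\begin{equation}\label{rho}
\rho_H(x,y)=e^{-b_H(o)}\frac{\rho_o(x,y)}{\rho_o(x,\xi)\,\rho_o(y,\xi)}
\end{equation}
defines a proper distance on $H$. It does not depend on $o$, it is $\Gamma$-equivariant, and $\rho_{H^t}=e^{-t}\rho_H$. We call
$$Q_H(x,u)=\{y\in H:\rho_H(x,y)\leq e^u\}$$
the \emph{box of level $u$} centred at $x$. The word \emph{ball} is kept for $d_H$.

The set of triples $(H,x,y)$ with $\rho_H(x,y)=1$ is the space of distinct triples of $\partial\tM$, which is compact modulo $\Gamma$. On this set $d_H(x,y)\asymp1$, and so by \eqref{contraction}
\begin{equation}\label{holder}
c\min(\rho_H,\rho_H^\kappa)\leq d_H\leq C\max(\rho_H,\rho_H^\kappa).
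\end{equation}
The Patterson--Sullivan measure is Ahlfors $h$-regular for $\rho_o$. It induces measures $\mu_H$ on the horospheres with $\mu_{H^t}=e^{-ht}\mu_H$ and $\mu_H(Q_H(x,u))\asymp e^{hu}$ for all $u$. Counting the points of a net, we obtain
\begin{equation}\label{volbox}
\vol Q_H(x,u)\asymp e^{hu}\qquad(u\geq0).
\end{equation}

The first lemma says that any box can be copied into any other one.

\begin{Lem}\label{copy}
For every $L\geq0$ there exists $s=s(L)\geq1$ with the following property. Given $u\in\R$ and pointed horospheres $(H,x)$, $(H',x')$, one can translate $(H',x')$ by an element of $\Gamma$ so that $Q_{H'}(x',u+L)\subset Q_H(x,u+s)$ and
$$\tfrac12\rho_H\leq\rho_{H'}\leq2\rho_H\quad\text{on }Q_H(x',u+L)\cup Q_{H'}(x',u+L).$$
\end{Lem}

\begin{proof}
Pushing both horospheres by $u$, we may assume $u=0$. By \eqref{rho} and compactness, there is $\varepsilon=\varepsilon(L)$ such that the inequalities hold, and $\rho_H(x',y)\leq1$, whenever $(H',x')$ is $\varepsilon$-close to $(H,y)$. By minimality this can be achieved with $d_H(x,y)$ bounded in terms of $\varepsilon$.
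\end{proof}

The second is the usual estimate for porous sets.

\begin{Lem}\label{porous}
For every $s\geq0$ there exists $\zeta\in(0,1)$ with the following property. Let $F\subset H$ and $v_0<\dots<v_k\leq u$, with $v_i-v_{i-1}\geq s+2$. Assume that, for $1\leq i\leq k$, every box of level $v_i$ contains a box of level $v_i-s$ disjoint from $F$. Then a subset of $F$ which is $e^{v_0}$-separated for $\rho_H$ has at most $C\zeta^ke^{h(u-v_0)}$ points in any box $Q$ of level $u$.
\end{Lem}

\begin{proof}
Let $F_i$ be the union of the boxes of level $v_i$ centred on $F\cap Q$. A maximal disjoint family of these boxes has at least $c\,e^{-hv_i}\mu_H(F_i)$ members. For $i\geq1$, each member contains a box of level $v_i-s-1$ disjoint from $F_{i-1}$. Hence $\mu_H(F_{i-1})\leq\zeta\mu_H(F_i)$ with $\zeta=\zeta(s)<1$. Since $\mu_H(F_k)\leq Ce^{hu}$, we get $\mu_H(F_0)\leq C\zeta^ke^{hu}$, and the lemma follows.
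\end{proof}

\subsection{Distortion functions}
For $u\in\R$ we set
\begin{align*}
D(u)&=\sup_{H,x}\ \sup\{d_H(x,y):\rho_H(x,y)\leq e^u\},\\
E(u)&=\sup_{H,x}\ \inf\{d_H(x,y):\rho_H(x,y)\geq e^u\},\\
m(u)&=\inf_{H,x}\ \inf\{d_H(x,y):\rho_H(x,y)\geq e^u\}.
\end{align*}
By \eqref{holder}, $0<m\leq E\leq D<\infty$. By \eqref{contraction}, each function $f\in\{D,E,m\}$ satisfies
\begin{equation}\label{scaling}
e^sf(u)\leq f(u+s)\leq e^{\kappa s}f(u)\qquad(s\geq0).
\end{equation}

\begin{Lem}\label{chain}
\begin{enumerate}
\item If a path from $x$ to $y$ has length $\ell$ in $H$, avoids the centre of $H'$, and $\rho_{H'}\leq L\rho_H$ on it, then $d_{H'}(x,y)\leq C_L(\ell+1)$.
\item For $u,s\geq0$, we have $D(u+s)\leq CD(u)D(s)$ and $m(u+s)\geq c\,m(u)m(s)$.
\end{enumerate}
\end{Lem}

\begin{proof}
A path of length $\ell$ in $H$ can be cut into at most $\ell/m(u)+1$ pieces shorter than $m(u)$, and the ends of each piece satisfy $\rho_H<e^u$. Taking $u=0$ gives (1), since these ends are at distance at most $D(\log L)$ in $H'$.

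If $\rho_H(x,y)\leq e^{u+s}$, then $x$ and $y$ are joined in $H^u$ by a path of length at most $D(s)$. We cut it into at most $CD(s)$ pieces whose ends satisfy $\rho_{H^u}<1$, hence $d_H\leq D(u)$. This is the first inequality of (2). If $\rho_H(x,y)\geq e^{u+s}$, we cut a minimizing geodesic of $H$ into at most $2d_H(x,y)/m(u)$ pieces whose ends satisfy $\rho_{H^u}<1$. Thus $m(s)\leq d_{H^u}(x,y)\leq2D(0)d_H(x,y)/m(u)$, which is the second.
\end{proof}

By subadditivity, $\beta=\lim_{u\to\infty}\frac1u\log D(u)\in[1,\kappa]$ exists and
\begin{equation}\label{beta}
D(u)\geq ce^{\beta u}\qquad(u\geq0).
\end{equation}
If moreover $m\geq cD$ on $[0,\infty)$, then $D(u+s)\asymp D(u)D(s)$, so that $m(u)\asymp D(u)\asymp e^{\beta u}$. In other words,
\begin{equation}\label{power}
m\geq cD\quad\Longrightarrow\quad d_H\asymp\rho_H^\beta\ \text{ wherever }\rho_H\geq1.
\end{equation}

\section{Thick points on horospheres of closed manifolds}\label{thick}

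In this section we show that $E$ and $D$ are comparable. This fails for the family of flat horospheres of a non-symmetric Heintze metric, where every point lies on a slowly contracted line going to the centre. The following lemma excludes such parallel families of curves when $M$ is closed. It will be used again in Section \ref{fields}.

\begin{Lem}\label{key}
Let $H$ be a horosphere centred at $\xi$, and let $\psi:H\to\R$ satisfy $|\psi(x)-\psi(y)|\leq\rho_H(x,y)$ whenever $\rho_H(x,y)\leq1$. Assume that for every $\gamma\in\Gamma$ with $\gamma\xi\neq\xi$ and every $x\notin\{\xi,\gamma\xi\}$,
\begin{equation}\label{alternative}
\psi(x)=\psi(\gamma\xi)\quad\text{or}\quad\psi(\gamma^{-1}x)=\psi(\gamma^{-1}\xi).
\end{equation}
Then $\psi$ is constant.
\end{Lem}

\begin{proof}
Let $\mathcal O$ be the set of triples of points of $\partial\tM\setminus\{\xi\}$ on which $\psi$ takes three distinct values. Among three points, two satisfy the same equality in \eqref{alternative}. Therefore
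\begin{equation}\label{disjoint}
\mathcal O\cap\gamma\mathcal O\neq\emptyset\quad\Longrightarrow\quad\gamma\xi=\xi.
\end{equation}

Let $z$ be a point such that $\psi$ is constant on no neighbourhood of $z$. Let $\omega(x,t)$ be the oscillation of $\psi$ on the closed unit ball of $H^{-t}$ centred at $x$. For large $t$ we have $\omega(x,t)\leq Ce^{-t}$. Call $(x,t)$ \emph{good} if $\omega(y,t+3)<\omega(x,t)/10$ for every $y$ in this ball. Start from $(z,t)$ and, as long as the pair is not good, replace it by a pair $(y,t+3)$ which violates the inequality. Since $\omega(z,t)>0$ and $e^3>10$, the process stops. The centre has then moved by at most $Ce^{-t}$ for $\rho_H$. So there are good pairs $(x_k,t_k)$ with $x_k\to z$ and $t_k\to\infty$.

The closed unit ball of $H^{-t_k}$ at $x_k$ is connected. It contains points $y_{k,1},y_{k,2},y_{k,3}$ at which $\psi$ equals its minimum on the ball, its maximum, and the mean of the two. As the pair is good, the product of the three unit balls of $H^{-t_k-3}$ centred at these points is contained in $\mathcal O$.

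Passing to a subsequence, choose $\gamma_k\in\Gamma$ such that $\gamma_k(H^{-t_k-3},y_{k,i})$ converges to some $(H_\infty,y_i)$ for $i=1,2,3$. Then $(y_1,y_2,y_3)\in\gamma_k\mathcal O$ for all $k\geq k_0$, and by \eqref{disjoint} the elements $\gamma_k^{-1}\gamma_{k_0}$ fix $\xi$. The point $\gamma_k^{-1}\gamma_{k_0}o$ stays at bounded distance from the point of $H^{-t_k}$ on the geodesic $(\xi,x_k)$, so it converges to $z$. The stabilizer of $\xi$ in $\Gamma$ is trivial or infinite cyclic. Hence it is infinite cyclic and $z$ is its second fixed point.

We have shown that $\psi$ is locally constant outside at most one point. As $n\geq2$, it is constant.
\end{proof}

\begin{Pro}\label{ED}
There exists $c>0$ such that $E(u)\geq cD(u)$ for all $u\geq0$.
\end{Pro}

\begin{proof}
Assume that $E(u_j)/D(u_j)\to0$, with $u_j\to\infty$. Choose horospheres $H_j$ and points $x_j,y_j$ with $\rho_{H_j}(x_j,y_j)\leq1$ and $d_j(x_j,y_j)\geq D(u_j)/2$, where $d_j$ is the distance of $H_j^{-u_j}$. After translating by $\Gamma$ and extracting, $(H_j,x_j)$ converges. Let $H$ be the limit horosphere and $\xi$ its centre. By \eqref{scaling}, the functions
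$$\psi_j=d_j(x_j,\cdot)/D(u_j)$$
satisfy $|\psi_j(x)-\psi_j(y)|\leq\rho_{H_j}(x,y)$ whenever $\rho_{H_j}(x,y)\leq1$. A subsequence therefore converges, locally uniformly on $\partial\tM\setminus\{\xi\}$, to a function $\psi$ with the Lipschitz property of Lemma \ref{key}. It is not constant, because $\psi_j(x_j)=0$ and $\psi_j(y_j)\geq1/2$. We reach a contradiction by checking \eqref{alternative}.

Let $\gamma\xi\neq\xi$, and let $x\notin\{\xi,\gamma\xi\}$ satisfy $\psi(x)\neq\psi(\gamma\xi)$. By \eqref{scaling} we can choose $s_j\to\infty$ so slowly that $E(u_j+s_j)=o(D(u_j))$. There is then a path $c_j$, of length $o(D(u_j))$ in $H_j^{-u_j}$, from $x$ to a point $z_j$ with $\rho_{H_j}(x,z_j)\geq e^{s_j}$. In particular $z_j\to\xi$.

The oscillation of $\psi_j$ on $c_j$ tends to $0$, so for large $j$ the paths $c_j$ avoid a fixed neighbourhood of $\gamma\xi$. By \eqref{rho}, the ratio $\rho_{\gamma H_j}/\rho_{H_j}$ is bounded on $c_j$, independently of $j$. Lemma \ref{chain}(1) shows that the distance from $x$ to $z_j$ in $\gamma H_j^{-u_j}$ is $o(D(u_j))$. That is, $d_j(\gamma^{-1}x,\gamma^{-1}z_j)=o(D(u_j))$. In the limit, $\psi(\gamma^{-1}x)=\psi(\gamma^{-1}\xi)$.
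\end{proof}

\begin{Cor}\label{thickbox}
There exist $c_0\in(0,1)$ and $s_0>0$ such that, for all large $u$, every box of level $u$ in a horosphere $H$ contains a box of level $u-s_0$ all of whose points $z$ satisfy
\begin{equation}\label{defthick}
B_H(z,c_0D(u))\subset Q_H(z,u).
\end{equation}
\end{Cor}

A point satisfying \eqref{defthick} will be called \emph{$u$-thick}.

\begin{proof}
Let $Q_H(x,u)$ be the box and put $v=u-s(1)-1$. By Proposition \ref{ED}, there is $(H',x')$ such that $d_{H'}(x',y)\geq cD(v)$ whenever $\rho_{H'}(x',y)\geq e^v$. Apply Lemma \ref{copy} at level $v$ with $L=1$. Then $x'\in Q_H(x,u-1)$. A path from $x'$, stopped when $\rho_H(x',\cdot)$ first equals $e^{v+1}$, ends at $\rho_{H'}$-distance at least $e^v$ from $x'$. By Lemma \ref{chain}(1), its length in $H$ is at least $cD(v)-1$. By \eqref{scaling}, for a suitable $c_0$ and large $u$,
$$B_H(x',3c_0D(u))\subset Q_H(x',v+1).$$
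Choose $s_0\geq1$ with $e^{-s_0}\leq c_0$. Every $z\in Q_H(x',u-s_0)$ satisfies $d_H(x',z)\leq c_0D(u)$, and so $B_H(z,c_0D(u))\subset Q_H(x',v+1)\subset Q_H(z,u)$.
\end{proof}

\section{Quasi-isometry type and volume growth of horospheres}\label{growth}

In this section we prove Theorem \ref{main}. We begin with its second part, which follows quickly from the existence of thick points.

\subsection{Coarsely homogeneous horospheres}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Horospheres of symmetric spaces are homogeneous. Conversely, assume that $H$ is quasi-isometric to a proper geodesic space whose isometry group $G$ is cocompact. Any point of $H$ can then be sent to any other by a quasi-isometry of $H$ with uniform constants. By bounded geometry, $V(r)\leq C\vol B_H(y,Cr)$ for all $y$ and all $r\geq1$. Taking for $y$ a thick point, and using \eqref{volbox} and \eqref{scaling}, we get
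$$V(3D(v))\leq Ce^{hv}\qquad(v\geq0).$$

For large $u$, define $v\in[0,u]$ by $D(v)=m(u)$. Some horosphere contains a path of length less than $2D(v)$ whose ends are at Hamenst\"adt distance at least $e^u$. This path carries the centres of $ce^{u-v}$ disjoint boxes of level $v$, and they all lie in one ball of radius $3D(v)$. Hence $u-v$ is bounded, and $m\geq cD$. By \eqref{power}, $d_H\asymp\rho_H^\beta$ at large distances.

In particular $H$ has polynomial growth, and so does the compactly generated locally compact group $G$, which is quasi-isometric to $H$. The asymptotic cones of such a group are Carnot groups with sub-Finsler metrics (Breuillard \cite{Br}, after Gromov, Pansu and Losert). On the other hand, $e^{-\beta t}d_H\asymp\rho_{H^t}^\beta$ up to an additive error $Ce^{-\beta t}$. Fix $x$ and choose $t_j\to\infty$ such that $(H^{t_j},x)$ converges modulo $\Gamma$ to some $(H',x')$. Then $(H',\rho_{H'}^\beta)$ is bi-Lipschitz equivalent to an asymptotic cone of $H$, hence to a Carnot group. Theorem \ref{boundary} concludes the proof.
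\end{proof}

\subsection{A weighted covering lemma}
The next lemma adds weights to the argument by which Papasoglu \cite{Pa} reproved Guth's inequality between Uryson width and volume \cite{Gu}.

\begin{Lem}\label{cover}
Let $U_i=B_H(x_i,r_i)$ be a locally finite cover of $H$ with $r_i\leq r_0$. Let $w_i>0$ and $R>0$. Then there is an index $j$ such that
$$\sum_{x_i\in B_H(x_j,r)}w_ir_i^n\ \geq\ c_nw_jr^n\qquad\text{whenever }(4n+2)r_0\leq r\leq R,$$
where $c_n>0$ depends only on $n$.
\end{Lem}

\begin{proof}
By bounded geometry, each $H^t$ contains an embedded $n$-cube whose opposite faces are at distance at least $c$. By \eqref{contraction}, $H$ contains an embedded $n$-cube $I$ whose opposite faces are more than $2R$ apart.

Let $Z_n$ be the finite set of indices $i$ such that $U_i$ meets $I$. Given $Z_k$, call $Z\subset Z_k$ \emph{separating} if each component of $\bigcup_{i\in Z_k\setminus Z}U_i$ has diameter at most $2R$. Let $Z_{k-1}$ be a separating subset which minimizes $\sum_{i\in Z}w_ir_i^{k-1}$. If $Z_0$ were empty, the components obtained for $k=1,\dots,n$ would form an open cover of $I$ of multiplicity at most $n$, with no member meeting two opposite faces. This contradicts Lebesgue's covering theorem. Choose $j\in Z_0$, and let $f_k(t)$ be the sum of $w_ir_i^k$ over the $i\in Z_k$ such that $U_i\subset B_H(x_j,t)$.

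Let $t\leq R$, and let $S_t$ be the sphere of radius $t$ about $x_j$. Remove from $Z_{k-1}$ the indices with $U_i\subset B_H(x_j,t)$, and add the indices of $Z_k$ with $U_i\cap S_t\neq\emptyset$. The new set is still separating. Indeed, each component of the remaining union lies either in $B_H(x_j,t)$ or in one of the former components. Hence
$$f_{k-1}(t)\leq\sum_{i\in Z_k,\ U_i\cap S_t\neq\emptyset}w_ir_i^{k-1}.$$
The ball $U_i$ meets $S_t$ only for $t$ in an interval of length $2r_i$. Integrating, we get $\int_0^Tf_{k-1}\leq2f_k(T+2r_0)$ for $T\leq R$. Since $f_0(t)\geq w_j$ for $t\geq r_0$, induction gives
$$f_k\bigl(t+(2k+1)r_0\bigr)\geq w_j\frac{t^k}{2^kk!}$$
as long as $t\geq0$ and the argument of $f_k$ is at most $R$. The case $k=n$ proves the lemma.
\end{proof}

\subsection{Volume growth}
Fix a horosphere $H$ and put
$$a(u)=D(u)^ne^{-hu}.$$
When $a(u)$ is large, the ball of radius $c_0D(u)$ at a $u$-thick point has much less volume than a Euclidean ball.

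\begin{Def}
A number $\varepsilon>0$ is \emph{admissible} if $H$ has a locally finite cover by balls $B_H(x_i,r_i)$ of bounded radii such that the measure $\nu=\sum r_i^n\delta_{x_i}$ satisfies $\nu(Q)\leq\varepsilon e^{hu}$ for all boxes $Q$ of sufficiently large level $u$.
\end{Def}

The unit balls centred on a net show that some number $\varepsilon_1$ is admissible.

\begin{Pro}\label{gain}
There exist $A_0,\theta,c>0$ such that, for every admissible $\varepsilon$, the following holds for all sufficiently large $u_0$. If $a\geq A_0\varepsilon$ on $[u_0,u_1]$, then
$$V(2R)\geq c\,\varepsilon^{-1}e^{\theta(u_1-u_0)}R^n\qquad\text{for all }R\geq D(u_1).$$
\end{Pro}

\begin{proof}
Fix a cover showing that $\varepsilon$ is admissible, with radii at most $r_0$. Let $F$ be the set of points which are $u$-thick for no $u\in[u_0,u_1]$. By Corollary \ref{thickbox} and Lemma \ref{porous}, there is $\theta>0$, depending only on $M$, such that for $u_0\leq v\leq u\leq u_1$ the part of $F$ in a box of level $u+1$ is covered by $Ce^{(h-2\theta)(u-v)}$ boxes of level $v$. We use the standard weight attached to a porous set,
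$$w=e^{-\theta\tau},\qquad\tau(x)=\min\bigl\{u_1,\max\{u_0,\log\rho_H(x,F)\}\bigr\},$$
with $\tau=u_1$ if $F$ is empty.

Let $Q=Q_H(x,u)$ with $u\in[u_0,u_1]$. For $u_0\leq v<u$, the set $Q\cap\{\tau\leq v\}$ is covered by $Ce^{(h-2\theta)(u-v)}$ boxes of level $v+1$, so its $\nu$-measure is at most $C\varepsilon e^{hu-2\theta(u-v)}$. Summing over $v=u_0,u_0+1,\dots$, we obtain
\begin{equation}\label{w1}
\int_Qw\,d\nu\leq C\varepsilon e^{(h-\theta)u}.
\end{equation}
We also have
\begin{equation}\label{w2}
\int_Qw\,d\nu\leq C\varepsilon e^{hu}w(x).
\end{equation}
Indeed, this follows from \eqref{w1} if $\tau(x)\leq u+1$, and otherwise $\tau\geq\tau(x)-1$ on $Q$.

Apply Lemma \ref{cover} with $w_i=w(x_i)$, and put $x=x_j$. Take $u_0$ so large that $c_0D(u_0)\geq(4n+2)r_0$. If $x$ were $u$-thick for some $u\in[u_0,u_1]$, the lemma with $r=c_0D(u)$ and \eqref{w2} would give $c_nc_0^nD(u)^n\leq C\varepsilon e^{hu}$. This is impossible if $A_0$ is large enough. Therefore $x\in F$ and $w(x)=e^{-\theta u_0}$.

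Finally, take a maximal subset of $B_H(x,R)$ which is $e^{u_1}$-separated for $\rho_H$. The boxes of level $u_1-1$ centred on it are disjoint and lie in $B_H(x,2R)$, so there are at most $CV(2R)e^{-hu_1}$ of them. The corresponding boxes of level $u_1$ cover $B_H(x,R)$. Lemma \ref{cover} with $r=R$ and \eqref{w1} now give
$$c_ne^{-\theta u_0}R^n\leq\int_{B_H(x,R)}w\,d\nu\leq C\varepsilon V(2R)e^{-\theta u_1}.\qedhere$$
\end{proof}

The next lemma lets us apply this proposition even when $a$ is not large.

\begin{Lem}\label{small}
Assume that there is a sequence $u_j\to\infty$ such that $a(u_j)\leq A$ and $m(u_j)/D(u_j)\to0$. Then every $\varepsilon>0$ is admissible.
\end{Lem}

\begin{proof}
Fix a large number $L$ and let $s=s(L)$. For large $j$ we have $m(u_j+L)<D(u_j)$. So in some horosphere $H'$ there is a path of length less than $D(u_j)$, contained in a box of level $u_j+L$, which joins the centre to a point at $\rho_{H'}$-distance $e^{u_j+L}$. By Lemmas \ref{copy} and \ref{chain}(1), every box of level $u_j+s$ in $H$ contains a path of $\rho_H$-diameter at least $e^{u_j+L}/2$ and of $d_H$-diameter at most $CD(u_j)$. Here and below, $c$ and $C$ do not depend on $L$.

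The union of the boxes of level $u_j$ centred on this path has volume at least $ce^Le^{hu_j}\geq ce^LD(u_j)^n/A$, and its $d_H$-diameter is less than $r=CD(u_j)$. Each of its points $y$ therefore satisfies
\begin{equation}\label{excess}
\vol B_H(y,r)\geq Nr^n,\qquad\text{where }N=ce^L/A.
\end{equation}
Choose $k$ large terms of the sequence $(u_j)$, at least $s+3$ apart, and let $r_*$ be the largest of the corresponding radii. Let $F$ be the set of points $y$ for which \eqref{excess} holds for no $r\in[1,r_*]$. For each chosen term, every box of level $u_j+s+1$ contains a box of level $u_j$ disjoint from $F$.

We cover $F$ by the balls of radius $2D(0)$ centred on a maximal subset of $F$ which is $1$-separated for $\rho_H$. By Lemma \ref{porous}, they contribute at most $C\zeta^ke^{hu}$ to the $\nu$-measure of a box of large level $u$, where $\zeta<1$ depends on $L$ but not on $k$. By Vitali's lemma, $H\setminus F$ is covered by balls $B_H(y_i,5r_i)$ such that $1\leq r_i\leq r_*$ and the $B_H(y_i,r_i)$ are disjoint and satisfy \eqref{excess}. By \eqref{volbox}, these contribute at most $CN^{-1}e^{hu}$ for large $u$. Thus $C(\zeta^k+N^{-1})$ is admissible. It remains to choose first $L$ and then $k$ large.
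\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Assume that
\begin{equation}\label{nogap}
\liminf_{r\to\infty}\frac{\log V(r)}{\log r}\leq n.
\end{equation}
Since $V(2D(u))\geq ce^{hu}$, we have $\beta\geq h/n$. By \eqref{beta}, $a$ is bounded below on $[0,\infty)$ by a positive constant.

There is no admissible $\varepsilon$ such that $a(u)\geq A_0\varepsilon$ for all large $u$. Otherwise, Proposition \ref{gain} with $u_0$ fixed and $R=D(u_1)\leq Ce^{\kappa u_1}$ would give $V(2R)\geq cR^{n+\theta/\kappa}$ for all large $R$, contrary to \eqref{nogap}. This has two consequences. First, $a$ does not tend to infinity. Second, small numbers are not admissible, so by Lemma \ref{small}
\begin{equation}\label{sublevel}
\inf\{m(u)/D(u):u\geq0,\ a(u)\leq A\}>0\qquad\text{for every }A.
\end{equation}

Let $u_j\to\infty$ be such that $a(u_j)$ is bounded. A ball of radius $m(u)$ lies in a box of level $u$. Hence, by \eqref{sublevel},
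$$V(m(u_j))\leq Ce^{hu_j}\leq CD(u_j)^n\leq Cm(u_j)^n,$$
and $V(r)/r^n$ does not tend to infinity. It follows that $a$ is bounded. Indeed, $\log a$ is Lipschitz by \eqref{scaling}. If $a$ were unbounded, we would have $a\geq A_0\varepsilon_1$ on arbitrarily long and arbitrarily remote intervals, and Proposition \ref{gain} would give $V(r)/r^n\to\infty$.

Thus $\beta=h/n$, and $m\geq cD$ by \eqref{sublevel}. By \eqref{power}, the distance $\limsup_{t\to\infty}e^{-\beta t}d_{H^{-t}}$ is bi-Lipschitz equivalent to $\rho_H^{h/n}$. By Theorem \ref{boundary}, $M$ has constant curvature.

Finally, if $H$ is quasi-isometric to $\R^n$, then bounded geometry gives $V(r)\leq Cr^n$, so \eqref{nogap} holds.
\end{proof}

\section{Killing fields on horospheres}\label{fields}

In this section we prove Theorem \ref{killing}. Let $G_H$ be the identity component of $\Isom(H)$. We show that if $G_H$ is not trivial, then it acts cocompactly on $H$, so that Theorem \ref{main}(2) applies.

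\subsection{Stability of orbits}
We start with a standard way of producing Killing fields.

\begin{Lem}\label{derivative}
Let $\sigma_j,\sigma_j'$ be Riemannian metrics on larger and larger compact parts of a connected manifold, converging smoothly on compact sets to a metric $\sigma$. Let $g_j$ satisfy $g_j^*\sigma_j'=\sigma_j$. Assume that the $1$-jet of $g_j$ at a point $x_j\to x$ is at distance $e_j>0$ from that of the identity, that $e_j\to0$, and that $(\sigma_j'-\sigma_j)/e_j\to0$ smoothly on compact sets. Then, in local coordinates, a subsequence of $(g_j-\id)/e_j$ converges smoothly on compact sets to a non-zero Killing field of $\sigma$.
\end{Lem}

\begin{proof}
The identity $g_j\circ\exp^{\sigma_j}_y=\exp^{\sigma_j'}_{g_jy}\circ\,d_yg_j$ shows that if the $1$-jet of $g_j-\id$ at $y$ is $O(e_j)$, then $g_j-\id=O(e_j)$ in every $C^k$ norm on a normal ball about $y$. Chains of normal balls extend this bound to any compact set. A limit of $(g_j-\id)/e_j$ is a vector field $Y$ with non-zero $1$-jet at $x$. Dividing $g_j^*\sigma_j'-\sigma_j'=\sigma_j-\sigma_j'$ by $e_j$ gives $\mathcal L_Y\sigma=0$.
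\end{proof}

Let $P$ be the orthonormal frame bundle of $\tM$, with a $\Gamma$-invariant metric. It is a principal $O(n)$-bundle over $T^1\tM$. Its restriction $P_H$ to a horosphere is the frame bundle of $H$. We give $P_H$ its natural intrinsic metric, for which $\Isom(H)$ acts freely, properly and isometrically. We write $p\sim p'$ if some isometry between the horospheres of the frames $p$ and $p'$ maps $p$ to $p'$. This is a closed equivalence relation on $P$, and $p\sim\gamma p$ for all $\gamma\in\Gamma$.

For $p\in P_H$, let $\mathfrak k_p\subset T_pP_H$ be the tangent space to $G_Hp$. Killing fields are determined from their $1$-jets by a linear differential equation along curves, so the union of the $\mathfrak k_p$ is closed. Thus $\dim\mathfrak k_p=\dim G_H$ is upper semicontinuous, and by minimality it is constant. Consequently $\mathfrak k_p$ depends continuously on $p$. The same equation shows that the orbits $G_Hp$ have uniformly bounded second fundamental forms.

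\begin{Lem}\label{slice}
There exists $\varepsilon_0>0$ such that $\exp_p(w)\not\sim p$ whenever $p\in P_H$ and $w\in T_pP_H$ is orthogonal to $\mathfrak k_p$, with $0<|w|\leq\varepsilon_0$.
\end{Lem}

\begin{proof}
Otherwise there are $g_j\in\Isom(H_j)$ with $g_jp_j=\exp_{p_j}(w_j)$, where $0\neq w_j\perp\mathfrak k_{p_j}$ and $w_j\to0$. We may assume that $p_j\to p\in P_H$ and that $w_j/|w_j|$ tends to a unit vector $w\perp\mathfrak k_p$. Write the $H_j$ as graphs over compact parts of $H$. Lemma \ref{derivative} gives a Killing field of $H$ whose lift to $P_H$ has the value $w$ at $p$. So $w\in\mathfrak k_p$, a contradiction.
\end{proof}

An \emph{orbit path} in $H$ is a path $s\mapsto g(s)x$, where $g$ is a continuous path in $G_H$.

\begin{Lem}\label{shadow}
There exists $\delta>0$ with the following property. Let $c$ be an orbit path in $H$ and $c'$ a path in $H'$, such that $(H,c(s))$ and $(H',c'(s))$ are $\delta$-close in $T^1\tM$ for all $s$. Then there is an orbit path $c''$ in $H'$ with $d_{H'}(c'(s),c''(s))\leq1$ for all $s$.
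\end{Lem}

\begin{proof}
Lift $c$ to a path $q(s)$ in one orbit in $P_H$. Parallel transport in $P\to T^1\tM$ along short geodesics gives a lift $q'(s)\in P_{H'}$ of $c'$ which is $C\delta$-close to $q(s)$.

Decrease $\varepsilon_0\leq1$ so that the normal exponential map of each orbit is a local diffeomorphism, with uniform bounds, on vectors of length at most $2\varepsilon_0$. We lift $q'$ through the normal exponential map of $G_{H'}q'(0)$. This gives $q'(s)=\exp_{p(s)}w(s)$, with $p(s)$ continuous in the orbit and $w(0)=0$, for as long as $|w(s)|\leq\varepsilon_0$. If $|w(s)|$ never reaches $\varepsilon_0$, we take for $c''$ the projection of $p$.

Suppose that $|w(s)|=\varepsilon_0$ occurs for arbitrarily small $\delta$. We have $p(s)\sim q'(0)$ and $q(0)\sim q(s)$. Translate the pair $(q(0),q'(0))$ and the triple $(p(s),w(s),q(s))$ by two elements of $\Gamma$, and let $\delta\to0$. Since $\sim$ is closed, we obtain frames $p,q$ and a vector $w\perp\mathfrak k_p$ of length $\varepsilon_0$ with $p\sim q\sim\exp_p(w)$. This contradicts Lemma \ref{slice}.
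\end{proof}

\subsection{Orbits are coarsely dense}
From now on in this section we assume that $G_H$ is non-trivial for one horosphere, and hence for all.

\begin{Lem}\label{unbounded}
For every $H$, all orbits of $G_H$ in $H$ are unbounded.
\end{Lem}

\begin{proof}
We first show, by the degree argument used for Newman's theorem, that the diameters of the orbits in $H$ have no common bound. If they had one, $G_H$ would be compact and would contain an involution $g\neq\id$. For large $t$, the diffeomorphism $g$ moves the points of $H^t$ by much less than the injectivity radius. Let $f(x)$ be the midpoint of $x$ and $gx$ in $H^t$. The map $f$ is smooth and properly homotopic to the identity. It satisfies $f\circ g=f$ and is the identity on the fixed set of $g$, which has measure zero. So a regular value outside this set has an even number of preimages, although $f$ has degree one. This is absurd.

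Next, suppose that $(H_j,x_j)\to(H,x)$ and that the diameter of $G_{H_j}x_j$ tends to infinity or is infinite. For every $r$, orbit paths from $x_j$, stopped at distance $r$, subconverge to a continuum in $\Isom(H)x$ which joins $x$ to a point at distance $r$. The component of $x$ in the closed submanifold $\Isom(H)x$ is $G_Hx$. Hence $G_Hx$ is unbounded.

These two facts give a horosphere with one unbounded orbit. All its orbits are then unbounded. By minimality and the second fact, the same holds for every horosphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{killing}]
Put $\bar d_H(x,y)=d_H(G_Hx,G_Hy)$. Choose $t_0>0$ such that $(H,x)$ and $(H^t,x)$ are $\delta$-close for $0\leq t\leq t_0$. For such $t$, Lemma \ref{shadow} shows that two points of one $G_H$-orbit satisfy $\bar d_{H^t}\leq2$. With \eqref{contraction}, this gives $\bar d_{H^t}\leq e^{-t}\bar d_H+2$. Iterating, we get $\bar d_{H^t}\leq e^{-t}\bar d_H+C$ for all $t\geq0$. Define $\bar D$ like $D$, with $\bar d_H$ in place of $d_H$. Then
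\begin{equation}\label{Dbar}
\bar D(u-s)\leq e^{-s}\bar D(u)+C\qquad(s\geq0).
\end{equation}
If $\bar D$ is bounded, then $G_H$ is cocompact and Theorem \ref{main}(2) applies. Let us assume that $\bar D(u_j)\to\infty$ and find a contradiction.

We construct $H_j\to H$ and $\psi_j$ as in the proof of Proposition \ref{ED}, using $\bar d$ and $\bar D$. By \eqref{Dbar}, the $\psi_j$ have the same Lipschitz property up to an additive error $C/\bar D(u_j)$. So they subconverge, locally uniformly away from the centre $\xi$ of $H$, to a non-constant function $\psi$ with the Lipschitz property of Lemma \ref{key}. Moreover, $\psi_j$ is constant on the orbits in $H_j^{-u_j}$. It remains to check \eqref{alternative}.

Let $\eta=\gamma\xi\neq\xi$, and let $x\notin\{\xi,\eta\}$ satisfy $\psi(x)\neq\psi(\eta)$. Let $U\subset\partial\tM$ be a connected open neighbourhood of $\xi$ whose closure contains neither $x$ nor $\eta$. By Lemma \ref{unbounded}, there is an orbit path $c_j$ in $H_j^{-u_j}$ which starts at $x$ and ends when it first meets $\overline U$, at a point $z_j$. After extraction, $z_j\to z\in\overline U$ and the $c_j$ converge in the Hausdorff sense to a continuum $\Lambda$, disjoint from $U$, on which $\psi=\psi(x)$. In the same way we obtain a continuum $\Lambda'$, joining $\eta$ to $\overline U$, on which $\psi=\psi(\eta)$. The set $U\cup\Lambda'$ is connected and disjoint from $\Lambda$. Hence $\xi$ and $\eta$ are joined by a path which avoids a compact neighbourhood $W$ of $\Lambda$.

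We move the centre along this path. There are horospheres
$$H(0)=H,\ H(1),\ \dots,\ H(k)=\gamma H,$$
centred outside $W$, such that $(H(i),y)$ and $(H(i+1),y)$ are as close as we wish for all $y\in W$. The distance between two geodesics issuing from $y$ does not increase as they run back to $y$. So we can arrange that $(H(i)^{-u},y)$ and $(H(i+1)^{-u},y)$ are $\delta/2$-close for all $y\in W$ and $u\geq0$. For large $j$, this remains true, with $\delta$ instead of $\delta/2$, when we replace $H(0)$ and $H(k)$ by $H_j$ and $\gamma H_j$.

We now apply Lemma \ref{shadow} $k$ times, starting from $c_j$, to obtain an orbit path in each $H(i)^{-u_j}$. Each step moves the path by $O(e^{-u_j})$ for $\rho_o$, and $k$ does not depend on $j$, so all these paths stay in $W$ for large $j$. The last one is an orbit path in $\gamma H_j^{-u_j}$ whose ends converge to $x$ and $z$. The function $\psi_j\circ\gamma^{-1}$ is constant on it. Hence $\psi(\gamma^{-1}x)=\psi(\gamma^{-1}z)$. Shrinking $U$ to $\xi$, we get $\psi(\gamma^{-1}x)=\psi(\gamma^{-1}\xi)$. This proves \eqref{alternative} and contradicts Lemma \ref{key}.
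\end{proof}

\section{An isometry between horospheres of two manifolds}\label{isometry}

In this section we prove Theorem \ref{two}. The main step is that, in the absence of Killing fields, the intrinsic geometry distinguishes nearby frames, even when they belong to different horospheres.

\begin{Pro}\label{discrete}
Assume that the horospheres in $\tM$ have no non-zero Killing field. Then there exists $\varepsilon>0$ such that distinct equivalent frames are more than $\varepsilon$ apart in $P$.
\end{Pro}

\begin{proof}
By Lemma \ref{slice}, the statement holds with some $\varepsilon'>0$ for frames of one horosphere.

Let $f:H\to H'$ be an isometry between distinct horospheres. Its displacement in $\tM$ is unbounded. Indeed, if the centres differ, then $b_{H'}$ is unbounded on $H$. If $H'=H^t$, bounded displacement would imply that $|d_H-d_{H^t}|$ is bounded, contrary to \eqref{contraction}. By continuity, if $f$ moves some frame by less than a given number, then it moves some frame by exactly that number.

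Suppose now that $p_j\sim p_j'$ are distinct and that their distance tends to $0$. For large $j$ their horospheres $H_j,H_j'$ are distinct. Let $f_j:H_j\to H_j'$ be the isometry with $f_jp_j=p_j'$.

Assume first that $H_j'=H_j^{t_j}$, so that $t_j\to0$. Choose a frame $q_j$ which $f_j$ moves by exactly $\varepsilon'$. Modulo $\Gamma$, the pairs $(q_j,f_jq_j)$ subconverge to two equivalent frames of one horosphere at distance $\varepsilon'$, which is impossible. So the statement holds with some $\varepsilon''>0$ for frames of concentric horospheres.

In the general case, the centres $\xi_j,\xi_j'$ are therefore distinct for large $j$. Choose a frame $q_j$ which $f_j$ moves by exactly $\varepsilon''$. The quantity
$$(\xi_j|\xi_j')_y-\tfrac12\bigl(b_{H_j}(y)+b_{H_j'}(y)\bigr)$$
does not depend on $y\in\tM$. Both Busemann functions are bounded at the base points of $p_j$ and of $q_j$, and the Gromov product tends to infinity at the base point of $p_j$. Hence it tends to infinity at the base point of $q_j$ as well. Modulo $\Gamma$, the pairs $(q_j,f_jq_j)$ subconverge to equivalent frames of concentric horospheres at distance $\varepsilon''$, which is again impossible.
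\end{proof}

\begin{Pro}\label{extension}
In the setting of Theorem \ref{two}, assume that $H_1$ has no non-zero Killing field. Then $f$ extends to a homeomorphism $\Phi:T^1\tM_1\to T^1\tM_2$ with the following properties.
\begin{enumerate}
\item $\Phi$ maps each horosphere isometrically onto a horosphere, and the induced map on frames is continuous.
\item $\Phi$ is equivariant for an isomorphism $\iota:\Gamma_1'\to\Gamma_2'$ between finite index subgroups.
\item There is $\lambda\neq0$ such that $\Phi(H^t)=\Phi(H)^{\lambda t}$ for all $H$ and $t$.
\end{enumerate}
\end{Pro}

\begin{proof}
Let $\mathcal R\subset P_1\times P_2$ be the closed set of pairs of frames which correspond under an isometry between their horospheres. The fibre of $\mathcal R$ over $p\in P_1$ is empty or is an equivalence class in $P_2$. By Proposition \ref{discrete} it is $\varepsilon$-separated, so it consists of a finite number $N(p)$ of $\Gamma_2$-orbits. The function $N$ is upper semicontinuous, is $\Gamma_1$-invariant, and depends only on the horosphere of $p$. By minimality it is constant, and it is positive because $f$ exists. It follows that the fibre depends continuously on $p$, and that $\mathcal R\to P_1$ is a covering map. By symmetry, so is $\mathcal R\to P_2$.

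Dividing by $O(n)$, we get coverings $\mathcal R/O(n)\to T^1\tM_i$. Since $n\geq2$, the spaces $T^1\tM_i$ are simply connected. So each component of $\mathcal R/O(n)$ projects homeomorphically onto both of them. The pairs coming from one isometry between horospheres form a connected subset of $\mathcal R/O(n)$. The component containing those which come from $f$ therefore defines a homeomorphism $\Phi$ which extends $f$ and satisfies (1).

The group $\Gamma_1\times\Gamma_2$ permutes the components, and each factor acts on the set of components freely and with finitely many orbits. Hence the stabilizer of our component is the graph of an isomorphism between finite index subgroups. This is (2).

By (2) and compactness, $\Phi$ is a quasi-isometry. Two horospheres are concentric exactly when they are at finite Hausdorff distance, so $\Phi(H^t)=\Phi(H)^{\tau(t,H)}$ for a continuous function $\tau$. It is $\Gamma_1'$-invariant, and by minimality in $\tM_1/\Gamma_1'$ it does not depend on $H$. It is then additive in $t$, so $\tau=\lambda t$. Finally $\lambda\neq0$ because $\Phi$ is injective.
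\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Assume first that $H_1$, and hence $H_2$, has a non-zero Killing field. By Theorem \ref{killing}, both $\tM_i$ are symmetric. In the hyperbolic space of real dimension $n+1$ over the division algebra $\mathbb F$, horospheres have growth of degree $n-1+\dim_\R\mathbb F$. So the two spaces are homothetic. In a symmetric space the shape operator $S$ of the horospheres is parallel along their normal geodesics, and the metric of $H^t$ is $\langle e^{-tS}\cdot,e^{-tS}\cdot\rangle$. If $f$ preserves $S$, it is thus an isometry $H_1^t\to H_2^t$ for all $t$, and these maps form an isometry $\tM_1\to\tM_2$.

Assume now that there is no such field, and apply Proposition \ref{extension}. Let $\gamma\in\Gamma_1'$ be non-trivial, and let $H$ be centred at its attracting fixed point. Then $\gamma H=H^{\ell_1(\gamma)}$, so $\iota(\gamma)\Phi(H)=\Phi(H)^{\lambda\ell_1(\gamma)}$. Hence $\ell_2(\iota(\gamma))=|\lambda|\,\ell_1(\gamma)$, which proves (1).

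Suppose that $f$ preserves the second fundamental form $\mathrm{II}$. By equivariance, minimality and continuity, $\Phi$ preserves it on every horosphere. Fix $H\subset\tM_1$ and put $H'=\Phi(H)$. Under our identifications, $\Phi|_{H^t}$ is a map $f_t:H\to H'$. Let $\sigma_t$ be the metric of $H^t$, and let $\sigma_t'$ be the pull-back by $f_0$ of the metric of $(H')^{\lambda t}$. The diffeomorphism $g_t=f_0^{-1}\circ f_t$ of $H$ satisfies $g_t^*\sigma_t'=\sigma_t$. By equivariance and compactness it has bounded displacement, and its $1$-jets tend to those of the identity as $t\to0$. Uniformly on $H$, in every $C^k$ norm,
$$\sigma_t=\sigma_0-2t\,\mathrm{II}+O(t^2),\qquad\sigma_t'=\sigma_0-2\lambda t\,\mathrm{II}+O(t^2),$$
and $\mathrm{II}\geq c\,\sigma_0$.

If $\lambda\neq1$, we can choose a small $t$ and $\alpha<1$ such that $\sigma_t'\leq\alpha^2\sigma_t$. Then
$$d_{\sigma_t}(x,y)=d_{\sigma_t'}(g_tx,g_ty)\leq\alpha\,d_{\sigma_t}(x,y)+C,$$
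which is impossible since $H$ is unbounded. So $\lambda=1$ and $\sigma_t'-\sigma_t=O(t^2)$.

Fix $x\in H$, and let $e(t)$ be the distance from the $1$-jet of $g_t$ at $x$ to that of the identity. If $e(t)/t^2$ were unbounded as $t\to0$, Lemma \ref{derivative} would give a non-zero Killing field on $H$. Hence $e(t)=O(t^2)$, and $t\mapsto f_t(x)$ has zero derivative at $t=0$. Applying this to every $H^s$, we see that $f_t$ does not depend on $t$. Thus $f$ is an isometry $H_1^t\to H_2^t$ for all $t$. The metric of $\tM_i$ is the orthogonal sum of $dt^2$ and the metric of $H_i^t$, so these maps form an isometry $\tM_1\to\tM_2$.
\end{proof}

\section{Appendix}

We deduce Theorem \ref{boundary} from the following published results.

\begin{enumerate}
\item[(a)] (Bonk--Kleiner \cite[Theorem 1.1]{BK}.) Let $Z$ be a compact Ahlfors $n$-regular metric space of topological dimension $n$. A uniformly quasi-M\"obius action on $Z$ which is cocompact on distinct triples is quasisymmetrically conjugate to a M\"obius action on the round sphere $\mathbb S^n$.

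\item[(b)] (Dymarz--Fisher--Xie \cite[Theorem 1.1]{DFX}, extending theorems of Sullivan, Tukia and Chow.) Every Carnot group $N$ has a left invariant Carnot--Carath\'eodory distance with the following property. Any uniformly quasiconformal group of $N\cup\{\infty\}$ which is cocompact on distinct triples is quasiconformally conjugate to a conformal group.

\item[(c)] (Cowling--Ottazzi \cite{CO}; the case $N=\R^2$ is classical.) Let $\dim N\geq2$. Either all conformal homeomorphisms of $N\cup\{\infty\}$ are affine and fix $\infty$, or $N\cup\{\infty\}$ is the boundary of a negatively curved symmetric space and they are induced by isometries of that space.

\item[(d)] (Heinonen--Koskela \cite[Section 7]{HK}.) Let the boundary of a negatively curved symmetric space have Hausdorff dimension $q>1$ for its round or Carnot--Carath\'eodory distance. A quasisymmetric map from it onto an Ahlfors $q$-regular space preserves the class of the $q$-dimensional Hausdorff measure.

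\item[(e)] (See Furman \cite{Fu}.) Consider an isomorphism between the fundamental groups of two closed negatively curved manifolds. If the boundary map preserves the Patterson--Sullivan measure class, then the marked length spectra are proportional.

\item[(f)] (Hamenst\"adt \cite{Ha2}, using Besson--Courtois--Gallot \cite{BCG}.) A closed negatively curved manifold with the marked length spectrum of a negatively curved locally symmetric manifold of dimension at least three is isometric to it.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{boundary}]
Fix $p\in H$. By \cite[Lemma 2.2]{BK}, there is a distance $\hat d$ on $H\cup\{\xi\}=\partial\tM$ such that
$$\hat d(x,y)\asymp\frac{d(x,y)}{(1+d(x,p))(1+d(y,p))}.$$
By \eqref{rho} we have $1+\rho_H(x,p)\asymp\rho_o(x,\xi)^{-1}$, and so $\hat d\asymp\rho_o^\beta$. Thus $\hat d$ is Ahlfors regular of dimension $q=h/\beta$, and its Hausdorff measure is in the Patterson--Sullivan class. The action of $\Gamma$ is uniformly quasi-M\"obius for $\hat d$, and it is proper and cocompact on distinct triples.

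If $\beta=h/n$, we apply (a). If $(H,d)$ is a Carnot group, we apply (b) and (c), noting that $\Gamma$ fixes no point of $\partial\tM$. In both cases $\Gamma$ acts as a cocompact lattice on a negatively curved symmetric space $X_0$ whose boundary has Hausdorff dimension $q$, and there is an equivariant quasisymmetric map $\partial X_0\to(\partial\tM,\hat d)$. In the first case $X_0$ is real hyperbolic. By (d) and (e), the marked length spectra of $M$ and $X_0/\Gamma$ are proportional. By (f), the two manifolds are homothetic.
\end{proof}

\end{document}
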